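\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\def\bC{{\mathbb C}}
\def\bQ{{\mathbb Q}}
\def\bP{{\mathbb P}}
\def\C{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\M{{\mathcal M}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{FUNCTION FIELDS WITH MANY INDEPENDENT ELLIPTIC SUBFIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a genus $g$ function field of characteristic 0 has at most
$O(\sqrt g\,\log g)$ elliptic subfields with algebraically independent
$j$-invariants. Hence every family of genus $g$ curves with completely
decomposable Jacobians has dimension $O(\sqrt g\,\log g)$. We also show that
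the least genus needed to cover $r$ arbitrary elliptic curves lies between
constant multiples of $r^2/\log^2 r$ and $r\,2^{r/3}$. The upper bound
disproves a conjecture of Hidalgo.
\end{abstract}

\maketitle

\section{Introduction}

We consider curves $C$ of genus $g$ whose function fields have several
elliptic subfields, and ask how many of these subfields can be chosen freely.
In genus 2 the answer is two, by the gluing construction of Frey and Kani
\cite{FK}. For subfields of degree 3, Shaska \cite{Sh} parameterized the
corresponding surface in $\M_2$ and computed the two $j$-invariants on it.

Much less is known for large $g$. Ekedahl and Serre \cite{ES} asked whether
the genus is bounded when $\Jac(C)$ is completely decomposable, that is,
isogenous to a product of elliptic curves. Moonen and Oort
\cite[Question 6.7]{MO} asked for which $g$ such curves occur in families.
For examples see Paulhus and Rojas \cite{PR} and Auffarth \cite{Au}, and for
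restrictions in special cases see Lu and Zuo \cite{LZ} and Chen, Lu, and Zuo
\cite{CLZ}. Hidalgo \cite{Hi} asked for the least genus $e(r)$ that suffices
to cover any $r$ given elliptic curves. He proved an upper bound of order
$r\,2^{r/2}$ and conjectured that it is sharp.

The earlier bounds known to us for the number of independent elliptic
subfields, and for the dimension of a family of completely decomposable
Jacobians, are linear in $g$. For instance, the estimate for families with a
fixed isogeny factor recalled in \cite{Q} gives about $g/2$. Pirola \cite{P2}
proved a quadratic lower bound for the genus of curves on a very general
abelian variety of dimension $r$. It does not apply to products of elliptic
curves, which have only $r$ moduli.

Our Main Theorem bounds the number of independent elliptic subfields by
$O(\sqrt g\,\log g)$. It holds for simple factors of $\Jac(C)$ of any
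dimension. The same bound follows for the dimension of a family of completely
decomposable Jacobians, and we get $e(r)\gg r^2/\log^2r$. We also show that
$e(r)\ll r\,2^{r/3}$. We do not settle the question of Ekedahl and Serre, and
we do not determine whether $e(r)$ grows exponentially.

The proof is based on an invariant which we call the sweep. Fix some of the
elliptic curves and let the others vary. The image of $C$ in the fixed product
moves and sweeps out a variety, and the sweep is the largest dimension that
occurs. In section 3 we show that a small sweep forces the genus to be
exponentially large. The sweep of $C$ itself may be large. However, in section
4 we find a curve $D\subset C\times C$, other than the diagonal, on which the
differences of the given maps have sweep $O(\sqrt g)$. The genus of $D$ is
only $O(g^2)$, so all but $O(\sqrt g\,\log g)$ of these differences are
constant. The corresponding elliptic curves are then covered by a proper
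quotient of $C$, and we use induction.

Several ingredients come from earlier work. Varying one factor while
projecting to the others is an idea of Pirola \cite{P1}, developed by Voisin
\cite{Voi}. Lemma \ref{chain} is a form of the argument used to bound the
degree of Fano varieties by Nadel \cite{Na}, Campana \cite{Ca}, and Koll\'ar,
Miyaoka, and Mori \cite{KMM}. The minors of section 4 are related to the
adjoint forms of Collino and Pirola \cite{CP}. The threshold $\sqrt g$ for
divisors on $C\times C$ is familiar from Vojta \cite{Voj} and Kouvidakis
\cite{Ko}.

\section{Genus $g$ Fields With Independent Elliptic Subfields}

Let $k_0\subset k$ be algebraically closed fields of characteristic 0, for
example $\overline\bQ\subset\bC$. Let $C$ be a smooth projective irreducible
curve over $k$ and $K=k(C)$. Only finitely many varieties and maps occur in
each argument, so we may assume that $k/k_0$ has finite transcendence degree.
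All subfields of $k$ considered below contain $k_0$.

\medskip

{\it Fields of definition.} Suppose an abelian variety $A$ over $k$ has a
model over an algebraically closed subfield. Then its abelian subvarieties,
finite subgroups, and polarizations are defined over that subfield. Hence
there is a smallest algebraically closed field $k_A\subset k$ over which $A$
has a model. It is the algebraic closure of the field generated by the moduli
point of $A$, for any polarization. If $B$ is a quotient of $A$ then
$k_B\subset k_A$. We fix a model of each $A$ over $k_A$.

\begin{definition}
Simple abelian varieties $A_1,\dots,A_r$ over $k$ are {\bf independent} if
there are algebraically closed subfields $L_1,\dots,L_r$ of $k$ such that
$$k_{A_b}\subset L_a \quad\text{if and only if}\quad b\neq a .$$
\end{definition}

Equivalently, no $k_{A_a}$ is algebraic over the compositum of the others.
Elliptic curves are independent if and only if their $j$-invariants are
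algebraically independent over $k_0$.

We fix the fields $L_a$, and keep them when we pass to a subcollection. For
subsets $I,J$ of $N:=\{1,\dots,r\}$ put
$$A_I=\prod_{a\in I}A_a,\qquad L_J=\bigcap_{a\in J}L_a,\qquad L_\emptyset=k.$$
If $I$ and $J$ are disjoint then $A_I$ is defined over $L_J$. The $A_a$ are
simple and pairwise non-isogenous, so the abelian subvarieties of $A_I$ are
the $A_S$ with $S\subset I$. We write $I+a$ for $I\cup\{a\}$ and $I-a$ for
$I\setminus\{a\}$.

\medskip

{\it Loci.} Let $z_a:C\to A_a$ be morphisms, and view $z_I=(z_a)_{a\in I}$ as
a point of $A_I(K)$. Let $q\subset k$ be an algebraically closed field over
which $A_I$ is defined. The coordinates of $z_I$ generate a subfield $q(z_I)$
of $K$. We denote by $\Loc(z_I/q)$ the smallest closed subvariety of $A_I$
that is defined over $q$ and contains $z_I(C)$. It is irreducible, and its
model over $q$ has function field $q(z_I)$.

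If $q'\subset q$ is another such field, then
$\Loc(z_I/q)\subset\Loc(z_I/q')$. Equality holds if and only if the dimensions
agree, and also if and only if $\Loc(z_I/q)$ is defined over $q'$. In that case
\begin{equation}\label{free}
\text{every element of $q$ that is algebraic over $q'(z_I)$ lies in $q'$,}
\end{equation}
since adjoining any other such element to $q'$ would lower the transcendence
degree of $z_I$. Recall also that a subvariety defined over each of several
fields is defined over their intersection.

\begin{definition}
For disjoint $I,J\subset N$ let $\rho(I,J)=\dim\Loc(z_I/L_J)$. The {\bf sweep}
of $(z_1,\dots,z_r)$ is the maximum of the numbers $\rho(I,J)$.
\end{definition}

The function $\rho$ is non-decreasing in $I$ and in $J$. The sweep does not
increase on passing to a subcollection.

\bigskip

{\bf Main Theorem:}
{\it Let $K=k(C)$ have genus $g\geq2$.

i) If $\Jac(C)$ has $r$ independent simple isogeny factors, then
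$$r\leq 600\,\sqrt g\,\log_2 g .$$

ii) The $j$-invariants of all the elliptic subfields of $K$, of all degrees,
generate a field of transcendence degree at most $600\sqrt g\,\log_2g$ over
$k_0$.}

\medskip

Part ii) is a special case of i). A simple abelian variety is an isogeny
factor of $\Jac(C)$ if and only if $C$ has a non-constant map to it, and we
will work with such maps. We have not tried to optimize the constant; the
bound is of interest for large $g$.

\section{The Varieties Swept Out by a Curve}

In this section we prove the following.

\begin{prop}\label{small}
Let $C$ have genus $g\geq 1$, let $A_1,\dots,A_r$ be independent, and let
$z_a:C\to A_a$ be non-constant morphisms with sweep $s$. Then
$$r\leq s\,\log_2(32\,s\,g).$$
\end{prop}

We will construct a tower of varieties of dimension at most $s$, which has at
least $r-4s$ steps, each of degree at least 2. The degree of the whole tower
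is then bounded by the next lemma.

\subsection{Chains of Curves}

\begin{lemma}\label{chain}
Let $X$ be a smooth projective variety of dimension $n\geq1$ over an
algebraically closed field $q\subset k$. Let $q(X)\subset K$ be an embedding
over $q$ such that every element of $k$ algebraic over $q(X)$ lies in $q$. Let
$\cL$ be a nef line bundle on $X$ such that $\omega_X\otimes\cL^{-1}$ has a
nonzero section. Then
$$(\cL^n)\leq \big(n(2g-2)\big)^n .$$
\end{lemma}

\begin{proof}
The embedding gives a morphism $C\to X_k$. It is non-constant, because
$q(X)\not\subset k$. Spread it out to a smooth projective family of curves
$p:\C\to T$ over a smooth $q$-variety $T$ with $q(T)\subset k$, together with
a dominant morphism $\phi:\C\to X$.

Replace $X$ by a smooth projective model, mapping to $X$, of the algebraic
closure of $q(X)$ in $q(\C)$. Pull back $\cL$ and shrink $T$. This preserves
the hypotheses and does not decrease $(\cL^n)$. Now there is a dense open set
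$U\subset\C$ on which $\phi$ is smooth and has irreducible non-empty fibers.

\smallskip

{\it The degree of the curves.} Let $m$ be the degree of $\phi^*\cL$ on the
fibers of $p$. Take a general $u\in U$ and let $t=p(u)$. Choose a smooth
subvariety $T'\ni t$ of dimension $n-1$ such that the restriction of $\phi$ to
$p^{-1}(T')$ is \'etale at $u$. Its Jacobian gives a section of
$\omega_{\C_t}\otimes\phi^*\omega_X^{-1}$ on $\C_t$ that is nonzero at $u$.
The given section of $\omega_X\otimes\cL^{-1}$ is nonzero at $\phi(u)$. Hence
$m\leq2g-2$.

\smallskip

{\it Connectedness.} A link from $x$ to $y$ is a pair $(u,u')\in U\times_TU$
with $\phi(u)=x$ and $\phi(u')=y$. Both maps $U\times_TU\to\phi(U)$ are smooth
and surjective with irreducible fibers. So the chains of $i$ links that start
at $x\in\phi(U)$ form an irreducible variety. Let $V_i(x)$ be the closure of
the set of their endpoints, and let $d_i$ be its dimension for general $x$.
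The variety $V_i(x)$ is irreducible and $x\in V_i(x)\subset V_{i+1}(x)$. If
there is a link from $x$ to $y$, then $V_i(y)\subset V_{i+1}(x)$.

Suppose $d_i=d_{i+1}$. Both ends $x,y$ of a general link are general in $X$,
so
$$V_i(y)=V_{i+1}(x)=V_i(x).$$
Thus the rational map $x\mapsto V_i(x)$ from $X$ to its Hilbert scheme, after
composition with $\phi$, is constant on the general fiber of $p$. Its
coordinates therefore lie in $q(X)\cap q(T)=q$. So $V_i(x)$ does not depend on
the general point $x$. As it contains $x$, it equals $X$. It follows that
$d_i$ increases strictly until it reaches $n$. Fix $x$ with $V_n(x)=X$.

\smallskip

{\it Multiplicities.} Let $\sigma$ be a nonzero section of $\cL^{l}$, and let
$(u,u')$ be a link from $y$ to $y'$ lying over $t\in T$. Let $\mu$ be the
order of $\phi^*\sigma$ along $\C_t$. The normal bundle of $\C_t$ is trivial.
So the leading term of $\phi^*\sigma$ along $\C_t$ is a nonzero section of a
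direct sum of line bundles of degree $lm$, and it vanishes at $u$ to order at
most $lm$. Since $\phi$ is smooth at $u$ and $u'$, we get
$$\mult_y\sigma\leq\mu+lm\leq\mult_{y'}\sigma+lm .$$
If $\mult_x\sigma>nlm$, then $\sigma$ would vanish on $V_n(x)=X$. Hence
$$h^0(X,\cL^l)\leq\binom{nlm+n}{n}.$$
Since $\cL$ is nef, $h^0(X,\cL^l)=(\cL^n)\,l^n/n!+O(l^{n-1})$. Therefore
$(\cL^n)\leq(nm)^n$.
\end{proof}

\subsection{Proof of Proposition \ref{small}}

We proceed in five steps.

\medskip

{\it Step 1: the sweep is attained on small sets.} Choose disjoint $I_1,J_1$
with $\rho(I_1,J_1)=s$. A choice of transcendence basis gives $I_0\subset I_1$
with $|I_0|\leq s$ and $\rho(I_0,J_1)=s$. Starting from the empty set, adjoin
elements of $J_1$ one at a time for as long as this can increase
$\rho(I_0,\cdot)$. We reach a set $J_0$ with $|J_0|\leq s$ such that
$\Loc(z_{I_0}/L_{J_0})$ is defined over $L_{J_0+a}$ for every $a\in J_1$. It
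is then defined over $L_{J_1}$, so $\rho(I_0,J_0)=s$.

By maximality, $\rho(I,J)=s$ for all disjoint $I\supset I_0$ and
$J\supset J_0$. Call $J$ admissible if it contains $J_0$ and is disjoint from
$I_0$. For admissible $J$ we obtain the following, using \eqref{free} for (b).

\begin{itemize}
\item[(a)] If $b\notin J$, then $z_b$ is algebraic over $L_J(z_{I_0})$.
\item[(b)] If $a\notin I_0\cup J$, then every element of $L_J$ that is
algebraic over $L_{J+a}(z_{I_0})$ lies in $L_{J+a}$.
\end{itemize}

\medskip

{\it Step 2: the field of constants.} For admissible $J$ let $q_J$ be the
field of those elements of $k$ that are algebraic over $L_J(z_{I_0})$. It is
algebraically closed and contains $L_J$. It shrinks as $J$ grows, so
$$\ell(J):=\dim\Loc(z_{I_0}/q_J)$$
is non-decreasing in $J$. Also $\ell(J)\leq s$. Hence there is an admissible
$J$ with $|J|\leq2s$ and
\begin{equation}\label{stable}
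\ell(J+a)=\ell(J)\quad\text{for all } a\notin I_0\cup J .
\end{equation}
Fix this $J$. Put $I=N\setminus J$, $q=q_J$, $\ell=\ell(J)$, and
$$X_H=\Loc(z_H/q)\quad\text{for } H\subset I .$$
By (a), $\dim X_H=\ell$ whenever $I_0\subset H\subset I$. Moreover $q(z_I)$ is
algebraic over $L_J(z_{I_0})$, so
\begin{equation}\label{const}
\text{every element of $k$ that is algebraic over $q(z_I)$ lies in $q$.}
\end{equation}

\medskip

{\it Step 3: the tower.} Let $I_0\subset H\subset I$ and $a\in I\setminus H$.
We claim that the projection $X_{H+a}\to X_H$ has degree at least 2.

Put $q'=q_{J+a}$. By (a) for $J+a$ and by \eqref{stable}, the variety
$\Loc(z_H/q')$ has dimension $\ell$. So it equals $X_H$, and $X_H$ is defined
over $q'$. Suppose the projection is birational. Since $z_a$ is non-constant,
we get a non-constant rational map from $X_H$ to $A_a$. As $A_a$ is simple, it
is a quotient of the Albanese variety of a smooth model of $X_H$. Hence
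$k_{A_a}\subset q'$. We also have $k_{A_a}\subset L_J$, because $a\notin J$.
By (b),
$$k_{A_a}\subset q'\cap L_J= L_{J+a}\subset L_a .$$
This contradicts independence and proves the claim.

\medskip

{\it Step 4: stabilizers.} For $I_0\subset H\subset I$, the identity component
of the stabilizer of $X_H$ in $A_H$ is $A_{S(H)}$ for some set $S(H)$. We have
$S(H)\subset I_0$, since $X_H\to X_{I_0}$ is generically finite. By
projection, $S(H)$ can only shrink as $H$ grows. For $a\in I_0$, the inclusion
$X_H\subset A_a\times X_{H-a}$ gives
$$\dim X_{H-a}\geq\ell-\dim A_a,$$
with equality if and only if $a\in S(H)$.

Let $a\in S(I_0)\setminus S(I)$. Then $\dim X_{I-a}>\dim X_{I_0-a}$. So some
$z_b$ with $b\in I\setminus I_0$ is not algebraic over $q(z_{I_0-a})$, and
$a\notin S(I_0+b)$. Adjoin one such $b$ to $I_0$ for each $a$. We get a set
$H$ with $|H|\leq2s$ and $S(H)=S(I)=:S$.

If $H=I$, then $r\leq4s$ and we are done. Otherwise put $X=X_{I\setminus S}$
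and $Y=X_{H\setminus S}$, so that
$$X_I=A_S\times X,\qquad X_H=A_S\times Y .$$
The stabilizer of $Y$ is finite. The varieties $X$ and $Y$ have the same
dimension $n\leq s$, and $n\geq1$ because $I\setminus S$ is non-empty. By
Step 3,
\begin{equation}\label{tower}
\deg(X\to Y)\geq2^{|I|-|H|}\geq2^{\,r-4s}.
\end{equation}

\medskip

{\it Step 5: the degree of the tower.} In characteristic 0, the Gauss map of a
subvariety of an abelian variety is generically finite if the stabilizer is
finite, see \cite[\S4]{GH} or \cite{Ab}. Thus the invariant $n$-forms of
$A_{H\setminus S}$ define a generically finite rational map from $Y$ to a
projective space.

Choose a smooth projective model $\tilde X\to X$ over $q$ on which the
pullbacks of these forms generate an invertible subsheaf
$\cL\subset\omega_{\tilde X}$. Then $\cL$ is globally generated and
$(\cL^n)\geq\deg(X\to Y)$. By \eqref{const}, Lemma \ref{chain} applies to
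$q(\tilde X)=q(z_{I\setminus S})\subset K$. Together with \eqref{tower} it
gives
$$2^{\,r-4s}\leq\big(n(2g-2)\big)^n\leq(2sg)^s .$$
This is the required inequality. \qed

\section{Proof of Main Theorem}

Let $g\geq2$, let $A_1,\dots,A_r$ be independent, and let $z_a:C\to A_a$ be
non-constant morphisms. We denote the two projections of $C\times C$ by $x$
and $y$.

\subsection{The Matrix of Derivatives}

Choose a non-constant $f\in K$ of degree at most $g$, for example one whose
only pole is a Weierstrass point. Its ramification divisor $R$ has degree
$$\delta=2g-2+2\deg f\leq4g-2 .$$
Every derivation $\partial$ of $k$ has a unique extension to $K$ with
$\partial f=0$. We denote it by the same letter.

Let $I,J\subset N$ be disjoint. Choose a basis $(\eta_i)$ of the invariant
1-forms of $A_I$ over $L_J$, and a $k$-basis $(\partial_j)$ of the derivations
of $k$ over $L_J$. The forms $z_I^*\eta_i$ lie in $\Omega_{K/L_J}$. We define
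a matrix and a column vector, with entries in $K$, by
$$\Phi=\Phi_{I,J}=\big(\langle z_I^*\eta_i,\partial_j\rangle\big)_{i,j},
\qquad v=\big(\langle z_I^*\eta_i,d/df\rangle\big)_i .$$

\begin{lemma}\label{minors}
Every $t\times t$ minor of $\Phi(x)-\Phi(y)$ is a rational function on
$C\times C$ whose poles are bounded by $x^*R+y^*R$. It vanishes to order at
least $t$ along the diagonal $\Delta$.
\end{lemma}

\begin{proof}
The entries vanish on $\Delta$, which gives the second claim. They have poles
only along fibers of $x$ and $y$.

Let $P\in C$ have local parameter $u$. Replacing $f$ by $1/f$ changes neither
$\Phi$ nor $R$, so we may assume that $f$ is regular at $P$. Let $\partial_j'$
be the extension of $\partial_j|_k$ to $K$ with $\partial'_ju=0$. It acts on
power series in $u$ coefficient by coefficient, so it preserves the local ring
of $P$. We have
$$\partial_j=\partial'_j-h_j\,\frac d{du},\qquad
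h_j=\frac{\partial'_jf}{df/du},$$
and $h_j$ has a pole of order at most $\mult_PR$. The pairings of
$z_I^*\eta_i$ with $\partial'_j$ and $d/du$ are regular at $P$. Hence
$$\Phi=\Phi_0-c\,h,$$
where $h$ is the row $(h_j)$, and the matrix $\Phi_0$ and the column $c$ are
regular at $P$.

The matrix $\Phi(y)$ is regular at the generic point of $x^{-1}(P)$. Since
$ch$ has rank at most 1, a minor of $\Phi(x)-\Phi(y)$ is there a polynomial of
degree at most 1 in the $h_j(x)$, with regular coefficients. This bounds the
pole along $x^{-1}(P)$. The same argument applies to $y^{-1}(P)$.
\end{proof}

\subsection{A Correspondence of Small Sweep}

\begin{prop}\label{corr}
There is an irreducible curve $D\subset C\times C$, which is not $\Delta$ and
not a fiber of $x$ or $y$, with the following properties. Its normalization
$\tilde D$ has genus at most $24g^2$, and the maps
$$w_a=z_a\circ x-z_a\circ y:\ \tilde D\to A_a\qquad(a\in N)$$
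have sweep at most $4\sqrt g+3$.
\end{prop}

\begin{proof}
Let $t=\lfloor4\sqrt g\rfloor+2$. Let $W$ be the $k$-span of the $t\times t$
minors of the matrices $\Phi_{I,J}(x)-\Phi_{I,J}(y)$, for all disjoint $I,J$.
We first find a curve $D\neq\Delta$, of degree between 1 and $\delta$ over
each factor, on which every element of $W$ vanishes.

If $W=0$, take a component of the curve $f(x)=f(y)+1$. Otherwise, by Lemma
\ref{minors}, $W$ defines a linear subsystem of $|x^*R+y^*R|$ whose fixed part
contains $\Delta$ with multiplicity $\mu\geq t$. Suppose that all other fixed
components are fibers. Then the moving part has numerical class
$$M=\alpha F_1+\beta F_2-\mu\Delta,\qquad \alpha,\beta\leq\delta,$$
where $F_1,F_2$ are the classes of the fibers. The moving part has no fixed
component, so $M$ is nef. From $M\cdot F_i\geq0$ we get $\alpha,\beta\geq\mu$.
Thus
$$0\leq M^2=2\alpha\beta-2\mu(\alpha+\beta)-\mu^2(2g-2)
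\leq2\delta^2-t^2(2g-2),$$
and
$$t^2\leq\frac{(4g-2)^2}{g-1}\leq16g+4 .$$
This contradicts $t>4\sqrt g+1$. So there is a fixed component $D$ that is
neither $\Delta$ nor a fiber. Then $1\leq D\cdot F_i\leq\delta$. Since $D$ is
not a component of $x^*R+y^*R$, every element of $W$ vanishes on $D$.

In both cases the Hodge index theorem gives $D^2\leq2\delta^2$. By adjunction,
the genus of $\tilde D$ is at most $1+\delta^2+\delta(2g-2)\leq24g^2$.

Now let $I,J$ be disjoint. In characteristic 0, the transcendence degree of
$L_J(w_I)$ over $L_J$ is the rank of the $k(D)$-linear map
\begin{equation}\label{rank}
\theta\mapsto\big(\langle w_I^*\eta_i,\theta\rangle\big)_i
\end{equation}
on the derivations of $k(D)$ over $L_J$. This space is spanned by those
$\theta$ whose restriction $\partial$ to $k$ is either 0 or one of the
$\partial_j$. For such $\theta$ and any $\psi\in K$ we have
$$\theta\big(\psi(x)\big)=(\partial\psi)(x)
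+\theta\big(f(x)\big)\,\frac{d\psi}{df}(x),$$
because both sides are derivations that agree on $k(f)$. The same holds for
$y$. The forms $\eta_i$ are invariant, so
$w_I^*\eta_i=x^*z_I^*\eta_i-y^*z_I^*\eta_i$. Hence the image of \eqref{rank}
lies in the span of $v(x)$, $v(y)$, and the columns of $\Phi(x)-\Phi(y)$. On
$D$ this matrix has rank at most $t-1$. So the sweep is at most
$t+1\leq4\sqrt g+3$.
\end{proof}

\subsection{Passing to a Subfield}

We prove part i) by induction on $g$. Take $D$ as in Proposition \ref{corr},
and let $I$ be the set of those $a\in N$ for which $w_a$ is constant. If there
are other indices, we apply Proposition \ref{small} to them on the curve
$\tilde D$. Since $4\sqrt g+3\leq7\sqrt g$, we get
\begin{equation}\label{loss}
r-|I|\leq7\sqrt g\,\log_2\big(32\cdot7\sqrt g\cdot24g^2\big)
\leq105\sqrt g\,\log_2g .
\end{equation}
If $|I|\leq1$ we are done. So assume $|I|\geq2$.

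Let $c\in A_I(k)$ be the value of $w_I$ and let $Z=z_I(C)$. Both projections
of $D$ are surjective, so $Z=Z+c$. The stabilizer of $Z$ is finite. Otherwise
$Z$ would be a translate of an abelian subvariety of dimension 1, hence of a
single factor $A_a$, whereas at least two of its coordinates are non-constant.
So $c$ has finite order $m$, and
$$(m z_I)\circ x=(m z_I)\circ y\quad\text{on } D .$$

Let $K'=k(mz_I)\subset K$. Since $D\neq\Delta$, the projections give two
different embeddings $K\to k(D)$. They agree on $K'$, so $[K:K']\geq2$. The
curve with function field $K'$ has non-constant maps $mz_a$ to all $A_a$ with
$a\in I$. Its genus $g'$ is therefore at least 2. By the Riemann--Hurwitz
formula $g-1\geq2(g'-1)$, so $g\geq3$ and $g'\leq2g/3$. By induction,
$$|I|\leq600\sqrt{2g/3}\,\log_2g\leq490\sqrt g\,\log_2g .$$
Adding \eqref{loss} gives $r\leq595\sqrt g\,\log_2g$, and the Main Theorem
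follows. \qed

\section{Moduli and Prescribed $j$-invariants}

In this section $k=\bC$.

\subsection{Decomposable Jacobians}

\begin{cor}
Let $g\geq2$ and let $Z\subset\M_g$ be an irreducible subvariety. Suppose
that, for a very general curve in $Z$, all simple factors of the Jacobian have
dimension at most $h$. Then
$$\dim Z\leq300\,h(h+1)\sqrt g\,\log_2g .$$
In particular, a family of curves with completely decomposable Jacobians has
at most $600\sqrt g\,\log_2g$ moduli.
\end{cor}

\begin{proof}
Let $k_0$ be a countable algebraically closed field of definition of $Z$. A
very general curve $C$ in $Z$ is generic over $k_0$. By Torelli's theorem,
$k_{\Jac(C)}$ has transcendence degree $\dim Z$ over $k_0$. Choose a minimal
set of simple factors $A_1,\dots,A_r$ such that $k_{\Jac(C)}$ is algebraic
over the compositum of the $k_{A_a}$. By minimality they are independent. Each
$k_{A_a}$ has transcendence degree at most $h(h+1)/2$, and the Main Theorem
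bounds $r$.
\end{proof}

\subsection{Curves Covering Given Elliptic Curves}

Let $e(r)$ be the least integer such that any $r$ complex elliptic curves are
all covered by one irreducible curve of genus at most $e(r)$. Hidalgo
\cite{Hi} requires in addition that the complementary factor of the Jacobian
be isogenous to a product of Jacobians. He proved the upper bound
$1+2^{(r-2)/2}\,r$ for even $r\geq4$ and $1+2^{(r-3)/2}(r-1)$ for odd
$r\geq5$, and conjectured that both are sharp. The next theorem holds with
either definition.

\begin{theorem}\label{er}
Let $r\geq2$ and $m=\lceil r/3\rceil$. Then
$$\frac{r^2}{(1200\log_2r)^2}\ \leq\ e(r)\ \leq\ 1+(3m-1)\,2^m .$$
\end{theorem}

\begin{proof}
Take $r$ elliptic curves whose $j$-invariants are algebraically independent
over $\bQ$. If a curve of genus $g\leq r^2$ covers them, then $g\geq2$ and the
Main Theorem gives $r\leq1200\sqrt g\,\log_2r$. This proves the lower bound.

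For the upper bound, first take three elliptic curves. Up to isogeny they have
equations
$$E_i:\ Y_i^2=X(X-1)(X-\lambda_i)$$
with distinct $\lambda_1,\lambda_2,\lambda_3$. The field
$F=\bC(X,Y_1,Y_2,Y_3)$ has degree 8 over $\bC(X)$. Its subfield
$\bC(X,Y_1Y_2,Y_1Y_3)$ is a biquadratic extension of $\bC(X)$ branched only at
the three points $\lambda_i$. It has genus 0, so it equals $\bC(U)$ for some
$U$. (Genus 0 extensions are used in the same way in the study of quadratic
twists, see \cite{RS}.) The quadratic extension $F/\bC(U)$ is ramified exactly
at the 12 places over $X=0,1,\infty$. Thus $F$ is hyperelliptic of genus 5.
Its Jacobian is isogenous to the product of $E_1,E_2,E_3$ and the Jacobian of
the genus 2 field $\bC(X,Y_1Y_2Y_3)$.

Now arrange $r$ given curves in $m$ triples, adding curves if necessary. After
M\"obius transformations of $U$, the $m$ resulting quadratic extensions of
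$\bC(U)$ have disjoint branch loci. Their compositum has degree $2^m$ and
$12m$ branch points. Its genus $g$ satisfies $2g-2=2^m(6m-2)$, so
$g=1+(3m-1)2^m$. Its Jacobian is isogenous to the product of the Jacobians of
its quadratic subextensions. So the complementary factor is isogenous to a
product of Jacobians.
\end{proof}

Hence Hidalgo's conjecture fails for all large $r$. It already fails for
$r=6$, where the conjectured value is 25 and Theorem \ref{er} gives
$e(6)\leq21$.

\subsection{The Rate of Growth}

The remaining gap is related to a question on gonality. Let $d(n)$ be the
least gonality of a curve covering $n$ elliptic curves whose $j$-invariants
are algebraically independent over $\bQ$. All such $n$-tuples are conjugate
under the automorphisms of $\bC$, so $d(n)$ is well defined.

\begin{prop}
The limit of $e(r)^{1/r}$ exists and equals $\inf_n d(n)^{1/n}$.
\end{prop}

\begin{proof}
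A curve of genus $g\geq2$ has gonality at most $g$, so $e(r)\geq d(r)$ for
$r\geq2$. This bounds the lower limit.

Conversely, fix $n$ and a curve of genus $h$ that attains $d=d(n)$. By
spreading out, every $n$-tuple in a dense open set of $j$-values is covered by
a curve of genus $h$ with a map of degree $d$ to $\bP^1$. The same then holds
for every $n$-tuple, because the tuples isogenous to a given one are Zariski
dense. Take $m$ such covers of $\bP^1$ and move their branch loci apart. Their
Galois closures are then linearly disjoint, since $\bP^1$ has no non-trivial
unramified cover. So the fiber product is irreducible, and by the
Riemann--Hurwitz formula its genus is at most $m\,d^{\,m-1}(h+d)$. Taking
$m=\lceil r/n\rceil$ gives $\limsup e(r)^{1/r}\leq d^{1/n}$.
\end{proof}

Since $d(3)=2$, the limit is at most $2^{1/3}$. We do not know whether it is
greater than 1.

\end{document}
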